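\documentclass{article}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\rd}{\mathrm{d}}
\newcommand{\e}{\varepsilon}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cB}{\mathcal{B}}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\var}{Var}
\DeclareMathOperator{\OO}{O}
\DeclareMathOperator{\oo}{o}

\title{Fluctuations of the determinant of Wigner matrices\\ with two moments}
\author{Claude}
\date{Autonomous unpublished manuscript}

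\begin{document}
\maketitle

\begin{abstract}
We find the asymptotic law of $\log|\det W|$ for a real ($\beta=1$) or complex ($\beta=2$) Wigner matrix $W$, assuming only that the entry distribution $\xi$ has mean zero and variance one. Up to a deterministic shift, it is the law of $\sum_{i<j}\log(1+|W_{ij}|^2)$ plus an independent Gaussian of variance $\beta^{-1}\log N$. It follows that the central limit theorem which Bourgade and Mody proved for subgaussian entries holds if and only if $\E(|\xi|^4\one_{|\xi|\le x})=\oo(\sqrt{\log x})$. We also characterize the distributions for which some other normalization gives a Gaussian limit. The proof makes no comparison with the Gaussian ensembles. It combines (1) a local law on the microscopic scale under two moments, (2) a martingale obtained by adding rows while moving the spectral parameter, and (3) the Efron--Stein inequality.
\end{abstract}

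\tableofcontents

\section{Introduction}

The semicircle law needs only two moments of the matrix entries. This paper describes the fluctuations of the determinant in the same generality. We begin with what is known, first without and then with the Hermitian symmetry.

\subsection{Non-Hermitian matrices.}
If the rows of a matrix are independent, the modulus of its determinant is a product of distances from each row to the span of the previous ones, and martingale methods apply. Nguyen and Vu \cite{NguVu} proved in this way that the log-determinant is asymptotically Gaussian when the entries have subexponential tails. Bao, Pan and Zhou \cite{BaoPanZho} reduced the hypothesis to four moments.

Recently Liu, Shao, Shi and Xu \cite{LSSX} showed that the same theorem holds when the variables $|a_{ij}|^4/\sqrt{\log(e+|a_{ij}|)}$ are uniformly integrable. For entries with bounded densities they found a second threshold, at $|a_{ij}|^4/\log(e+|a_{ij}|)$, up to which only the centering has to change. After normalizing by the true variance, they allow any power of the logarithm.

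\subsection{Hermitian matrices.}
For the Gaussian ensembles the central limit theorem is due to Delannay and Le Ca\"er \cite{DelLeC}. Tao and Vu \cite{TaoVu} extended it to Wigner matrices whose entries share four moments with a Gaussian. Bourgade and Mody \cite{BouMod} removed the moment matching, and proved that
\begin{equation}\label{classical}
\frac{\log|\det W|+\frac N2}{\sqrt{\beta^{-1}\log N}}\to\mathscr N(0,1)
\end{equation}
when the entries are subgaussian. They suggested that finitely many moments should be enough. Later work treats several energies \cite{BouModPai}, variance profiles \cite{Mod}, the spectral edge \cite{JKOP,Mod} and the maximum of the characteristic polynomial \cite{BouLopZei}. For Wigner matrices these results all concern light tails, and rely on comparison with the Gaussian ensembles. To our knowledge, \eqref{classical} was not known under a fourth moment assumption.

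For heavier tails, Aggarwal \cite{Agg} proved a local semicircle law and bulk universality under $2+\e$ moments. Benaych-Georges and Maltsev \cite{BenMal} showed that smooth linear statistics fluctuate on the scale $N^{1-\alpha/4}$ when the tail exponent is $\alpha\in(2,4)$. For sparse matrices, He \cite{He} showed that $\Tr W^2$ drives the fluctuations of the eigenvalue counting function. The sum $S_N$ below plays a similar role.

\subsection{Statement of results: The determinant.}

\begin{definition}\label{def}
Let $\nu$ be a probability measure on $\mathbb R$, not depending on $N$, with mean $0$ and variance $1$. In the real case ($\beta=1$), let $\xi$ have law $\nu$. In the complex case ($\beta=2$), let $\xi=(x+\ii y)/\sqrt2$, with $x,y$ independent of law $\nu$. A Wigner matrix is an $N\times N$ Hermitian matrix $W$ whose entries $(W_{ij})_{i\le j}$ are independent, such that $\sqrt NW_{ij}$ has the law of $\xi$ for $i<j$, and the $\sqrt N W_{ii}$ have a fixed centered law with finite variance.
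\end{definition}

No other assumption is made on the entries. Let
\[
S_N=\sum_{i<j}\Big(\log\big(1+|W_{ij}|^2\big)-\frac1N\Big),\qquad
a_N=\E\Big(\log\Big|\det\Big(W+\frac{\ii}{N}\Big)\Big|+\frac N2-S_N\Big).
\]

\begin{theorem}\label{main}
Let $W$ be a Wigner matrix and let $Z$ be a standard Gaussian independent of $W$. Then
\begin{equation}\label{maineq}
\lim_{N\to\infty}\ \sup_{x\in\mathbb R}\Big|\P\Big(\log|\det W|+\frac N2\le x\Big)-\P\Big(a_N+S_N+\sqrt{\beta^{-1}\log N}\,Z\le x\Big)\Big|=0.
\end{equation}
If $\E|\xi|^{11/3}<\infty$, then $a_N$ is bounded and can be omitted from \eqref{maineq}.
\end{theorem}

Since $S_N$ is a sum of independent, identically distributed variables, Theorem \ref{main} reduces every question about limit laws of $\log|\det W|$ to a classical one. Let $\Xi=\log(1+|\xi|^2/N)$, and let $b_N$ be the unique positive solution of
\begin{equation}\label{bN}
b_N^2=\beta^{-1}\log N+\tbinom N2\,\E\min(\Xi^2,b_N^2).
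\end{equation}

\begin{corollary}\label{cor}
Let $W$ be a Wigner matrix.
\begin{enumerate}
\item[(i)] The convergence \eqref{classical} holds if and only if
\begin{equation}\label{sharp}
\E\big(|\xi|^4\one_{|\xi|\le x}\big)=\oo\big(\sqrt{\log x}\big)\quad\text{as }x\to\infty .
\end{equation}
\item[(ii)] It holds with some deterministic sequence in place of $N/2$ if and only if $\E(|\xi|^4\one_{|\xi|\le x})=\oo(\log x)$.
\item[(iii)] There are deterministic $a_N'$ and $b_N'>0$ such that $(\log|\det W|-a_N')/b_N'\to\mathscr N(0,1)$ if and only if
\begin{equation}\label{lind}
N^2\,\P(\Xi\ge\e b_N)\to0\quad\text{for every }\e>0.
\end{equation}
In that case $b_N'/b_N\to1$.
\end{enumerate}
\end{corollary}

\begin{remark}
Suppose that $\P(|\xi|>x)\sim qx^{-\alpha}$ with $2<\alpha\le4$. Then \eqref{lind} holds, and integration by parts gives
\[
b_N^2\sim(\beta^{-1}+q)\log N\ \text{ if }\alpha=4,\qquad
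b_N^2\sim qN^{2-\alpha/2}\int_0^\infty\frac{\log(1+x)}{(1+x)x^{\alpha/2}}\,\rd x\ \text{ if }\alpha<4.
\]
\end{remark}

\begin{remark}
The limit need not be Gaussian, even if all moments of order less than $4$ are finite. Take $\xi$ real and symmetric, with $\P(|\xi|=x_l)=2/N_l^2$ and $x_l^2=N_l\exp((\log N_l)^{2/3})$ for $l\ge1$. Put the remaining mass on two points $\pm x_0$ chosen to give variance $1$, and let $N_l$ grow so fast that $x_{l-1}^4\le\log N_l$. For $N=N_l$, the number of pairs $i<j$ with $\sqrt N|W_{ij}|=x_l$ is asymptotically Poisson of mean $1$. With high probability no off-diagonal entry is larger, and the smaller ones contribute to $S_N$ a term of variance at most $\log N$. So along this subsequence, $\log|\det W|/(\log N)^{2/3}$ converges after centering to a Poisson law.
\end{remark}

The same description holds throughout the bulk. Let $\lambda_1\le\dots\le\lambda_N$ be the eigenvalues of $W$. Let $\rho(x)=\frac1{2\pi}\sqrt{(4-x^2)_+}$, and let $m_{sc}(z)=\int\rho(x)(x-z)^{-1}\rd x$. We use the principal logarithm, and extend both $\log$ and $m_{sc}$ to the real axis by continuity from above. Define
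\begin{gather*}
L_N(z)=\sum_j\log(z-\lambda_j)-N\int\log(z-x)\rho(x)\,\rd x,\\
S_N(E)=\sum_{i<j}\Big(\log\big(1-m_{sc}(E)^2|W_{ij}|^2\big)+\frac{m_{sc}(E)^2}{N}\Big),\qquad
a_N(E)=\E\big(L_N(E+\ii/N)-S_N(E)\big),\\
v_N=\E\min(|\xi|^4,N^2),\qquad \sigma_N^2=\log N+v_N .
\end{gather*}

\begin{theorem}\label{multi}
Let $W$ be a Wigner matrix. Let $E_1,\dots,E_p$ depend on $N$ and stay in a compact interval $I\subset(-2,2)$, and assume that $-\log(|E_i-E_j|+N^{-1})/\log N\to c_{ij}$. Let $(Z_i)_{i\le p}$ be a complex vector independent of $W$, whose real and imaginary parts are independent centered Gaussian vectors with covariance $(c_{ij})$. Then the bounded Lipschitz distance between the laws of
\[
\sigma_N^{-1}\big(L_N(E_i)\big)_{i\le p}\quad\text{and}\quad
\sigma_N^{-1}\Big(a_N(E_i)+S_N(E_i)+\sqrt{\beta^{-1}\log N}\,Z_i\Big)_{i\le p}
\]
tends to $0$. Under \eqref{sharp}, the vector $(L_N(E_i))_{i\le p}/\sqrt{\beta^{-1}\log N}$ converges in distribution to $(Z_i)_{i\le p}$.
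\end{theorem}

By Lemma \ref{wegner}, the probability that some $E_i$ is an eigenvalue tends to $0$, so the value given to $L_N$ on this event is irrelevant. We do not treat the edge, variance profiles or rates of convergence, and we do not claim that the exponent $11/3$ is optimal.

\subsection{Statement of results: Fluctuations of Individual Eigenvalues.}
Gustavsson \cite{Gus} and O'Rourke \cite{ORo} proved that bulk eigenvalues of the Gaussian ensembles have Gaussian fluctuations. This was extended to light-tailed Wigner matrices in \cite{BouMod,LanSos}. Condition \eqref{sharp}, and in particular a finite fourth moment, is enough here too. Define $\gamma_k$ by $\int_{-2}^{\gamma_k}\rho=k/N$.

\begin{theorem}\label{indiv}
Let $W$ be a Wigner matrix satisfying \eqref{sharp}. Fix $\e>0$, let $k_1,\dots,k_p\in[\e N,(1-\e)N]$, and assume that $1-\log(1+|k_i-k_j|)/\log N\to c_{ij}$. Then
\[
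\bigg(\frac{\pi N\rho(\gamma_{k_i})(\lambda_{k_i}-\gamma_{k_i})}{\sqrt{\beta^{-1}\log N}}\bigg)_{i\le p}
\]
converges in distribution to a centered Gaussian vector with covariance $(c_{ij})$.
\end{theorem}

\subsection{Outline of the proof.}
\emph{First step: regularization.} As in \cite{BouMod}, we start by moving the energy off the real axis. Section \ref{sec:reg} shows that replacing $E$ by $E+\ii/N$ changes the log-determinant by a tight amount. The inputs used for this purpose in \cite{BouMod} require more moments than we have. We replace them by a local law, proved in Appendix A, and by anticoncentration of quadratic forms.

\medskip\noindent
\emph{Second step: adding rows.} In Section \ref{sec:minors} we build the matrix one row at a time. The ratio of two consecutive determinants is a Schur complement, and to first order its logarithm has three random terms. One is an off-diagonal quadratic form in the new row, one is a sum of functions of single entries, and one is the fluctuation of the Stieltjes transform of the minor. The last term is not a martingale increment. It cancels if we evaluate the $k\times k$ minor at
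\[
z_k=z+(1-k/N)\,m_{sc}(z).
\]
When $v_N$ is large, the errors can be summed only over the last rows. The remaining minor is then evaluated far enough from the real axis for the Efron--Stein inequality to apply.

\medskip\noindent
\emph{Third step: independence.} The quadratic forms add up to a martingale, which is asymptotically Gaussian. Its variance comes from the last $\oo(N)$ rows, and these rows hardly affect $S_N$. This gives the independence in \eqref{maineq}; see Section \ref{sec:conclusion}.

\medskip
Row by row martingales are a standard tool for linear statistics \cite{BaiYao,BenMal}, and were used for extreme eigenvalues of minors in \cite{BCEHK}. The points $z_k$ are the analogue for minors of the characteristics used with Dyson Brownian motion in \cite{Bou,BouMod,SooWar}.

\subsection{Notation.}
Throughout, $N$ is large. The constants $c,C>0$ may depend on the entry laws, on $I$, and on the parameter $\kappa$ below. We write $\log\det(z-A)$ for $\Tr\log(z-A)$.

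\medskip\noindent
\emph{Entries.} Let $\delta=v_N/N$. Then $\delta\ge1/(2N)$, and $\delta\to0$ by dominated convergence. We normalize by the truncated variance:
\[
\theta^2=\E\big(|\xi|^2\one_{|\xi|\le\sqrt N}\big)\to1,\qquad H=W/\theta .
\]
Call an off-diagonal entry $h$ of $H$ \emph{large} if $|h|>1/\theta$. Put $\tilde h=h\one_{|h|\le1/\theta}$ and $\hat h=\tilde h-\E\tilde h$. Then
\begin{equation}\label{entries}
\P(h\text{ is large})\le\frac\delta N,\quad \E|h|^2\le\frac2N,\quad \E|\tilde h|^2=\frac1N,\quad \E|\tilde h|^4\le\frac{4\delta}N,\quad|\E\tilde h|^2\le\frac{2\delta}{N^2},
\end{equation}
where the last bound follows from $\E h=0$ and Cauchy--Schwarz. In the complex case we also have $|\E\hat h^2|\le CN^{-3/2}$. Indeed, by the symmetry between $x$ and $y$,
\[
\big|\E\big(\xi^2\one_{|\xi|>\sqrt N}\big)\big|\le\E\big(|xy|\one_{x^2+y^2>2N}\big)\le2\,\E|y|\,\E\big(|x|\one_{|x|>\sqrt N}\big)\le2N^{-1/2}.
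\]

\noindent
\emph{Minors.} For $0\le k\le N$, let $H_k$ be the upper left $k\times k$ block of $H$, and let $\E_k$ be the conditional expectation given $H_k$. For $z$ with $\eta=\im z>0$, set
\[
t=\frac kN,\qquad n=N\eta,\qquad\omega=\delta+\frac1n,\qquad G=(H_k-z)^{-1},\qquad s=s_k(z)=\frac1N\Tr G .
\]
Let $m$ be the root of $tm^2+zm+1=0$ in the upper half-plane, so that $t|m|^2<1$, and put
\[
\zeta=z+tm=-1/m,\qquad\Delta=s-tm .
\]
For $k<N$, let $h=(H_{j,k+1})_{j\le k}$ be the next column, and let $\cB$ be the event that it has a large entry. Thus $\P(\cB)\le\delta$. With $G^\circ$ the off-diagonal part of $G$, define
\[
D=D_k(z)=\frac{\det(z-H_{k+1})}{\det(z-H_k)}=z-H_{k+1,k+1}+h^*Gh,\qquad
Y=Y_k(z)=\hat h^*G^\circ\hat h,\qquad\tilde Y=\tilde h^*G^\circ\tilde h .
\]
We use the Ward identity $\sum_j|G_{ij}|^2=\sum_j|G_{ji}|^2=\im G_{ii}/\eta$ without comment. We also use the Schwarz--Pick inequality for an analytic self-map $f$ of the upper half-plane:
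\begin{equation}\label{pick}
|f'(z)|\le\im f(z)/\eta .
\end{equation}
It shows that $\log|f|$ and $\log\im f$ are $1$-Lipschitz in $\log\eta$ on vertical lines.

\medskip\noindent
\emph{Regular pairs.} Fix $\kappa\in(0,1)$. We call $(k,z)$ \emph{regular} if $|z|\le1/\kappa$, $n\ge\kappa$ and $\im\zeta\ge\kappa$. Then $|m|$, $|\zeta|$ and $\im m$ are of order one, and the derivatives $\partial_z\zeta=\zeta/(\zeta+tm)$ and $\partial_t\zeta=-1/(\zeta+tm)$ are bounded. Regularity persists, with a smaller $\kappa$, if $t$ changes by $\OO(1/N)$. By Harnack's inequality it also persists if $z$ moves by at most $\eta/2$.

\medskip\noindent
\emph{Error terms.} We write $\OO(\omega^{a-})$ for a quantity bounded by $C_\e\omega^{a-\e}$ for every $\e>0$. A random variable is \emph{tame} if each of its moments is bounded uniformly in $N$, regular pairs and matrix indices. The letter $M$ denotes a tame variable which may change from line to line. By H\"older's inequality,
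\begin{equation}\label{holder}
\E|MX|\le C_\e(\E|X|)^{1-\e}\quad\text{for tame $X$ and $0<\e<1$}.
\end{equation}

\section{Initial Regularization}\label{sec:reg}

The goal of this section is the following statement.

\begin{proposition}\label{reg}
For any sequence $E=E_N\in I$, the variables $L_N(E+\ii/N)-L_N(E)$ are bounded in probability as $N\to\infty$.
\end{proposition}

Our input, here and in the next section, is the following local law. It is proved in Appendix A.

\begin{theorem}\label{local}
Uniformly in regular $(k,z)$, in $i,j\le k$ and in $L\ge1$, we have
\begin{gather}
\P(|\Delta|>\kappa/4)\le Ce^{-cn},\label{ll1}\\
\P(|G_{ij}|\ge CL)\le Ce^{-cLn},\qquad \P(\im D\le c/L)\le Ce^{-cLn}\ \text{ if }k<N,\label{ll2}\\
\E|G_{jj}-m|^2=\OO(\omega^{1-}),\qquad\E|\Delta|^2=\OO(\omega^{3/2-}),\label{ll3}\\
N^{-1}\E|\partial_zs|\le C\big(N^{-1}+\omega^{1/2}/n\big).\label{ll4}
\end{gather}
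In particular $G_{ij}$, $s$ and $1/\im D$ are tame.
\end{theorem}

\begin{lemma}\label{quad}
Let $k<N$, let $(k,z)$ and $(k,z')$ be regular, and let $w\in\{z',\bar z'\}$. Then
\begin{gather}
\E|Y|^2\le\frac Cn,\qquad\E|Y|^4\le\frac{C\omega}n,\qquad\E|\tilde Y-Y|^2\le\frac{C\delta}{n^2},\qquad|\E_k\tilde Y|\le\frac{C\delta}n,\label{Ybounds}\\
\E_k\big(Y(z)Y(w)\big)=\frac2{\beta N^2}\Tr\big(G(z)G(w)\big)+\frac MN.\label{Ycov}
\end{gather}
\end{lemma}

\begin{proof}
Expanding the product,
\[
\E_k\big(Y(z)Y(w)\big)=\sum_{i\ne j}G_{ij}(z)\Big((\E|\hat h_1|^2)^2\,G_{ji}(w)+|\E\hat h_1^2|^2\,G_{ij}(w)\Big).
\]
Here $(\E|\hat h_1|^2)^2=N^{-2}+\OO(N^{-3})$. In the real case the two terms are equal, and in the complex case $|\E\hat h_1^2|^2=\OO(N^{-3})$. Since $\Tr GG^*=N^2\im s/n$ and the $G_{jj}$ are tame, this gives \eqref{Ycov} and the bound on $\E|Y|^2$.

Let $x_1,\dots,x_k$ be independent and centered, with $\E|x_j|^2\le1/N$ and $\E|x_j|^4\le C\delta/N$. For deterministic $a_j$,
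\begin{equation}\label{lin4}
\E\Big|\sum_ja_jx_j\Big|^4\le3\Big(\frac1N\sum_j|a_j|^2\Big)^2+\frac{C\delta}N\sum_j|a_j|^4\le\frac CN\sum_j|a_j|^4 .
\end{equation}
By \eqref{ll2}, $\E|G_{ij}|^4\le C\E|G_{ij}|^2+Ce^{-cn}$. Hence $N^{-1}\sum_j\E|G_{ij}|^4\le C/n$, and the same holds for $G_{ji}$. If $x$ is independent of $G$, the first inequality in \eqref{lin4} gives
\begin{equation}\label{row4}
\E|(G^\circ x)_i|^4+\E|(x^*G^\circ)_i|^4\le C\omega/n .
\end{equation}
The decoupling inequality \cite[Theorem 3.1.1]{PenGin} says that $\E|Y|^4\le C\E|\hat h^*G^\circ x|^4$, where $x$ is an independent copy of $\hat h$. Applying \eqref{lin4} to $\hat h$, and then \eqref{row4}, we obtain the fourth moment bound.

Finally, let $\mu=\E\tilde h\in\mathbb C^k$, so that $\|\mu\|^2\le2\delta/N$, and note that $\|G^\circ\|\le2/\eta$. We have
\[
\tilde Y-Y=\mu^*G^\circ\hat h+\hat h^*G^\circ\mu+\mu^*G^\circ\mu .
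\]
The first two terms are conditionally centered, each with variance at most $8\delta/n^2$. The last is bounded by $4\delta/n$.
\end{proof}

The next lemma excludes eigenvalues very close to a fixed energy. Its proof uses an invariance principle as in \cite{MOO}.

\begin{lemma}\label{wegner}
For any sequence $E=E_N$ in a compact subset of $(-2,2)$,
\[
\lim_{\e\to0}\limsup_{N\to\infty}\P\big(H\text{ has an eigenvalue in }[E-\e/N,E+\e/N]\big)=0 .
\]
\end{lemma}

\begin{proof}
Take $k=N-1$ and $z=E+\ii\e/N$. An eigenvalue in the interval forces $\im s_N(z)\ge1/(2\e)$. As $\E s_N=-\E(1/D)$, the probability is at most $2\E(\e/|D(z)|)$. By \eqref{pick}, $\e/|D(z)|\le1/|D(E+\ii/N)|$, which is bounded in $L^2$ independently of $\e$. So the probability is at most
\[
2\sqrt\e+C\,\P\big(|D(z)|\le\sqrt\e\big)^{1/2}.
\]

Now fix $\e$. The pair $(k,z)$ is regular, with a parameter depending on $\e$. Outside $\cB$,
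\[
D-(z+s+Y)=-H_{NN}+\sum_j\big(|\tilde h_j|^2-N^{-1}\big)G_{jj}+\tilde Y-Y,
\]
and the right side has second moment at most $C_\e\delta\to0$.

We replace the $\hat h_i$ in $Y$, one at a time, by independent centered Gaussians $g_i$ with the same covariance in $\mathbb R^2$. Let $\varphi$ be smooth, with $\one_{|w|\le2\sqrt\e}\le\varphi(w)\le\one_{|w|\le3\sqrt\e}$. The form $x^*G^\circ x$ is real-affine in $x_i$, and its coefficients are independent of $x_i$ and satisfy \eqref{row4}. Moreover $\E|\hat h_i|^3+\E|g_i|^3\le C\sqrt\delta/N$. By Taylor's formula, each replacement changes $\E\varphi(z+s+x^*G^\circ x)$ by at most $C_\e\sqrt\delta/N$. Therefore
\[
\P\big(|D(z)|\le\sqrt\e\big)\le\P\big(|Q|\le3\sqrt\e\big)+\oo(1),\qquad Q=z+s+g^*G^\circ g .
\]
Given $H_k$, the variable $Q$ is a polynomial of degree two in Gaussians. The Carbery--Wright inequality \cite[Theorem 8]{CarWri} bounds the conditional probability of $|Q|\le r$ by $Cr^{1/2}(\E_k|Q|^2)^{-1/4}$, with $C$ absolute. By \eqref{Ycov}, with $L=\e^{-1/2}$,
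\[
\E_k|Q|^2\ge\E_k|Y|^2\ge N^{-2}\Tr GG^*-\oo_\P(1)\ge L^{-1}\im s(E+\ii L/N)-\oo_\P(1).
\]
By \eqref{ll1}, $\im s(E+\ii L/N)\ge c$ with probability at least $1-Ce^{-cL}$, where the constants do not depend on $\e$. Hence $\limsup_N\P(|D(z)|\le\sqrt\e)\le C\e^{1/8}+Ce^{-cL}$, which tends to $0$ with $\e$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{reg}]
The deterministic parts of $L_N(E+\ii/N)$ and $L_N(E)$ differ by $\OO(1)$. Put $z=(E+\ii/N)/\theta$. The random parts differ by $-N\int s_N(w)\,\rd w$, taken along the vertical segment from $E/\theta$ to $z$. Suppose $H$ has no eigenvalue within $\e/N$ of $E/\theta$. Then $|\lambda-w|\ge c\e|\lambda-z|$ for every eigenvalue $\lambda$ and every $w$ on the segment, so $|s_N(w)-s_N(z)|\le C\e^{-1}\im s_N(z)$. The difference is therefore at most $C\e^{-1}|s_N(z)|$. Since $s_N(z)$ is tame, Lemma \ref{wegner} concludes the proof.
\end{proof}

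\section{Determinants of Minors}\label{sec:minors}

In this section we write $\ell(x)=\log(1-m^2x)=\log(\zeta+mx)-\log\zeta$ for $x\ge0$.

\subsection{Adding one row.}

\begin{proposition}\label{onerow}
Let $(k,z)$ be regular, with $k<N$. Then
\begin{equation}\label{expansion}
\log D=\log\zeta-m(\Delta+Y)+\sum_{j\le k}\Big(\ell(|h_j|^2)+\frac{m^2}N\Big)+r,
\end{equation}
where $\E|r|^2+\E|\E_kr|\le C(\omega^{6/5}+N^{-1})$.
\end{proposition}

\begin{proof}
Let $A=z+m\|h\|^2$ and $V=h^*(G-m)h$, so that $D=A+V-H_{k+1,k+1}$. Then $r=r_0+r_1+r_2$, where
\begin{gather*}
r_0=\log D-\log(A+V),\qquad r_1=\log A-\log\zeta-\sum_j\big(\ell(|h_j|^2)+m^2/N\big),\\
r_2=f+m(\Delta+Y),\qquad f=\log(A+V)-\log A .
\end{gather*}
The entry $H_{k+1,k+1}$ is real, centered and independent of $(H_k,h)$, and $1/\im(A+V)=1/\im D$ is tame. So Taylor's formula gives $\E|r_0|^2+\E|\E_kr_0|\le C/N$.

\medskip\noindent
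\emph{Step 1: the term $r_1$.} This term is independent of $H_k$. Let $x_j=|h_j|^2$, and for $\im w>0$ put
\[
\phi(w,x)=\log(w+mx)-\log(w+m/N),\qquad w_j=z+m\Big(\sum_{i<j}x_i+\frac{k-j}N\Big).
\]
The sum $\sum_j\phi(w_j,x_j)$ telescopes to $\log A-\log\zeta$, and $\phi(\zeta,x)=\ell(x)-\ell(1/N)$. Hence
\[
r_1=\sum_jd_j+\OO(N^{-1}),\qquad d_j=\phi(w_j,x_j)-\phi(\zeta,x_j).
\]
Apply Hoeffding's inequality to the variables $\min(Nx_i,K)$, with $K$ a large constant. It shows that $\im w_j\ge\kappa/2$ and $\im A\ge\kappa/2$ with probability at least $1-e^{-cN}$. Both quantities are always at least $\eta\ge\kappa/N$, so $1/\im w_j$ and $1/\im A$ are tame.

For deterministic $w$, let $b=1+1/\im w$. We claim that
\begin{equation}\label{phi}
\E|\phi(w,x_1)|^2+|\E\phi(w,x_1)|\le C_\e b^2\delta^{1-\e}/N .
\end{equation}
With $|\tilde h_1|^2$ in place of $x_1$, this follows from \eqref{entries} by Taylor expansion at $x=1/N$. Since $|w+mx|\ge c(1+x)/b$, this substitution changes $\phi$ by at most $Cb\log(1+x_1)\one_{h_1\text{ large}}$. For $p=1,2$, H\"older's inequality gives
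\[
\E\big(\log^p(1+x_1)\one_{h_1\text{ large}}\big)\le C_\e\E\big(x_1^\e\one_{h_1\text{ large}}\big)\le C_\e(2/N)^\e(\delta/N)^{1-\e},
\]
which proves \eqref{phi}. By Cauchy's formula, \eqref{phi} also holds for $\partial_w\phi$, with $b^4$ in place of $b^2$.

Let $y_j=\min(1,|w_j-\zeta|)$, so that $\E y_j^2\le C\delta$ by \eqref{entries}. If $|w_j-\zeta|\le1$ we integrate $\partial_w\phi$ along the segment $[\zeta,w_j]$, and otherwise we use \eqref{phi} at both endpoints. This gives
\[
\E\big(|d_j|^2\mid x_1,\dots,x_{j-1}\big)\le My_j^2\,\delta^{1-\e}/N,\qquad\big|\E(d_j\mid x_1,\dots,x_{j-1})\big|\le My_j\,\delta^{1-\e}/N .
\]
By \eqref{holder}, the martingale part of $\sum_jd_j$ has second moment $\OO(\delta^{2-})$, and the predictable part has $L^2$ norm $\OO(\delta^{3/2-})$. So $r_1$ satisfies the required bounds.

\medskip\noindent
\emph{Step 2: the term $f$ in the presence of a large entry.} Fix $j$, and let $g$ be the vector $h$ with its $j$th coordinate set to zero. Then
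\[
\frac{|V|}{1+\|h\|^2}\le|G_{jj}-m|+|(Gg)_j|+|(g^*G)_j|+|g^*(G-m)g| .
\]
The right side is independent of $h_j$, and its expectation is $\OO(\omega^{1/2-})$. To see this, use \eqref{ll3} for the diagonal terms; each of $(Gg)_j$, $(g^*G)_j$ and $g^*G^\circ g$ has second moment at most $C/n$. Summing over the position of a large entry,
\[
\E\Big(\one_\cB\min\Big(1,\frac{|V|}{1+\|h\|^2}\Big)\Big)=\OO(\omega^{3/2-}).
\]
The variables $A$ and $A+V$ are bounded in $L^1$, and the inverses of their imaginary parts are tame. So $f$ is tame. Also $|f|\le2|V/A|$ when $|V/A|\le1/2$, and $1+\|h\|^2\le M\im A$. Thus $|f|\le M\min(1,|V|/(1+\|h\|^2))$, and \eqref{holder} gives
\begin{equation}\label{onB}
\E\big(\one_\cB(|f|+|f|^2)\big)=\OO(\omega^{3/2-}).
\end{equation}

\noindent
\emph{Step 3: the term $r_2$.} Outside $\cB$ we have $A=\zeta+T$ and $V=\tilde V$, where
\[
T=m\sum_j\big(|\tilde h_j|^2-N^{-1}\big),\qquad\tilde V=Y+U,\qquad U=\Delta+\sum_j\big(|\tilde h_j|^2-N^{-1}\big)(G_{jj}-m)+\tilde Y-Y .
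\]
Put $\tau=|T|+\one_\cB$ and $y=\min(1,|\tilde V|)$. By \eqref{ll3}, \eqref{Ybounds} and Rosenthal's inequality,
\begin{equation}\label{norms}
\|Y\|_4\le C\omega^{1/2},\qquad\|U\|_2=\OO(\omega^{3/4-}),\qquad\E\tau^p\le C_p\delta\quad(p\ge2).
\end{equation}
Since $|\tilde V|^2y^2\le16(|Y|^4+|U|^2)$, it follows that
\begin{align*}
\E(|\tilde V|^2y)&\le\|\tilde V\|_2\|\tilde Vy\|_2=\OO(\omega^{5/4-}),\\
\E(|\tilde V|\tau^2)&\le\|Y\|_4\|\tau^2\|_{4/3}+\|U\|_2\|\tau^2\|_2=\OO(\omega^{5/4-}).
\end{align*}
Let $f_0=f\one_{\cB^c}$. We claim that
\begin{equation}\label{taylor}
|f_0+m\tilde V|^2+\big|f_0+m\tilde V+m^2(T\tilde V+\tilde V^2/2)\big|\le M(y^3+y\tau^2)+C\big(|\tilde V|^2y+|\tilde V|\tau^2\big).
\end{equation}
There are three cases. Outside $\cB$, when $|\tilde V|\le1$, we expand $f=\tilde V/A-\tilde V^2/(2A^2)+\OO(My^3)$ and use $1/A=-m-m^2T+\OO(M|T|^2)$. Outside $\cB$, when $|\tilde V|>1$, we have $y=1$ and $|f|\le M$, and we bound the terms separately. On $\cB$ we have $f_0=0$ and $\tau\ge1$, and we use $|\tilde V|^2\le|\tilde V|^2y+|\tilde V|$.

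Since $y\le|\tilde V|$, and since $y$ and $\tau$ are tame, the right side of \eqref{taylor} has expectation $\OO(\omega^{5/4-})$. Now write
\[
r_2=f\one_\cB+(f_0+m\tilde V)-m(U-\Delta).
\]
Then \eqref{onB}, \eqref{norms} and \eqref{taylor} give $\E|r_2|^2=\OO(\omega^{5/4-})$. As $|\E_k(U-\Delta)|\le C\delta/n$, they also give
\[
\E|\E_kr_2|\le C\,\E\big|\E_k(T\tilde V+\tilde V^2/2)\big|+\OO(\omega^{5/4-})\le C\,\E\big|\E_k(TY+Y^2/2)\big|+\OO(\omega^{5/4-}).
\]
Every term of $TY$ contains a centered factor independent of the other factors, so $\E_k(TY)=0$. By \eqref{Ycov}, $\E_kY^2=2\partial_zs/(\beta N)+M/N$. By \eqref{ll4}, its $L^1$ norm is at most $C(N^{-1}+\omega^{3/2})$. This completes the proof.
\end{proof}

\subsection{Summing over the rows.}
For $E\in I$, set
\[
z_N=\frac{E+\ii/N}\theta,\qquad m=m_{sc}(z_N),\qquad z_k=z_N+\Big(1-\frac kN\Big)m .
\]
Since $z_k+(k/N)m=z_N+m=-1/m$, the quantities $m$ and $\zeta$ attached to $(k,z_k)$ do not depend on $k$. All these pairs are regular, and $n_k=N\im z_k$ is of order $N-k+1$. Write $\omega_k=\delta+1/n_k$, and define the sum of martingale increments
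\[
X_N(E)=-m\sum_{k=0}^{N-1}Y_k(z_k).
\]

\begin{proposition}\label{sum}
There is a deterministic $c_N(E)$ such that
\[
\E\Big|\log\det(z_N-H)-\sum_{i<j}\ell(|H_{ij}|^2)-X_N(E)-c_N(E)\Big|\le C\big(1+\sqrt{N\delta^{6/5}}\big).
\]
If $N\delta^{6/5}\le1$, that is if $v_N\le N^{1/6}$, we can take $c_N(E)=N(\log\zeta+m^2)$.
\end{proposition}

\begin{proof}
Let $R_0=0$ and $R_k=\log\det(z_{k-1}-H_k)-\sum_{i<j\le k}\ell(|H_{ij}|^2)$. Let $J_0=0$, and for $1\le k\le N$ let
\[
J_k=\log\det(z_k-H_k)-\log\det(z_{k-1}-H_k)=m\int_0^1s_k(z_k+xm/N)\,\rd x .
\]
The pairs $(k,z_k+xm/N)$ are regular. By \eqref{ll4}, $J_k=ms_k(z_k)+e_k$ with $\E|e_k|\le C(N^{-1}+\omega_k^{3/2})$. In particular $\E|J_N|\le C$, so it is enough to study $R_N$.

We have $\log\det(z-H_{k+1})-\log\det(z-H_k)=\log D_k(z)$. Indeed, both sides are analytic logarithms of $D_k$ on the upper half-plane, and their difference vanishes at $\ii\infty$. When we add $J_k$ to \eqref{expansion}, the terms containing $s_k(z_k)$ cancel. Writing $r^{(k)}$ for the remainder in \eqref{expansion}, we get
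\begin{equation}\label{increment}
R_{k+1}-R_k=\log\zeta+\frac{2k}Nm^2-mY_k(z_k)+r^{(k)}+e_k .
\end{equation}
Let $k_*=\max(0,N-\lfloor\delta^{-6/5}\rfloor)$. Then $\sum_{k\ge k_*}(\omega_k^{6/5}+N^{-1})\le C$. The variables $r^{(k)}-\E_kr^{(k)}$ are martingale increments, so Proposition \ref{onerow} gives
\[
\E\Big|\sum_{k=k_*}^{N-1}(r^{(k)}+e_k)\Big|\le\Big(\sum_{k=k_*}^{N-1}\E|r^{(k)}|^2\Big)^{1/2}+\sum_{k=k_*}^{N-1}\big(\E|\E_kr^{(k)}|+\E|e_k|\big)\le C .
\]
If $N\delta^{6/5}\le1$, then $k_*=0$, and summing \eqref{increment} finishes the proof.

Otherwise put $k=k_*-1$, so that $n_k$ is of order $\delta^{-6/5}$ and $\omega_k\le C\delta$. By \eqref{Ybounds}, the terms of $X_N$ with index below $k_*$ have total variance at most $CN\delta^{6/5}$. It remains to prove the same bound for $\var R_{k_*}$.

The variable $R_{k_*}$ is a function of the independent vectors $(H_{ij})_{i\le j}$, $1\le j\le k_*$. Define $R^{(j)}$ in the same way, at the same point $z_k$, after deleting row and column $j$. It does not depend on the $j$th vector. By symmetry, $R_{k_*}-R^{(j)}$ has the law of $\log D_k(z_k)-\sum_i\ell(|h_i|^2)$. By \eqref{expansion}, this is a constant plus $r^{(k)}-m(\Delta+Y)$. The Efron--Stein inequality therefore gives
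\[
\var R_{k_*}\le N\,\E\big|r^{(k)}-m(\Delta+Y)\big|^2\le CN\big(\omega_k^{6/5}+N^{-1}+n_k^{-1}\big)\le CN\delta^{6/5}.\qedhere
\]
\end{proof}

\section{Conclusion of the Proof}\label{sec:conclusion}

We first find the limit of the martingale. We then return from $H$ to $W$ and prove the theorems, and finally we prove the corollary.

\subsection{The martingale.}
Let $k_0=N-\lfloor N/\log^3N\rfloor$ and $X_N'(E)=-m\sum_{k=k_0}^{N-1}Y_k(z_k)$. By \eqref{Ybounds},
\begin{equation}\label{early}
\E|X_N(E)-X_N'(E)|^2\le C\log\log N .
\end{equation}

\begin{proposition}\label{clt}
In the setting of Theorem \ref{multi}, the conditional law of $(X_N'(E_i))_{i\le p}/\sqrt{\beta^{-1}\log N}$ given $H_{k_0}$ converges weakly, in probability, to the law of $(Z_i)_{i\le p}$.
\end{proposition}

\begin{proof}
Take $E,E'\in I$, and let $m',z_k'$ be attached to $E'$. All error terms below are in $L^1$. We will use
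\begin{equation}\label{small}
\sum_k\big(N^{-1}+\omega_k^{1/2}/n_k\big)\le C\big(1+\sqrt\delta\log N\big)=\oo(\log N).
\end{equation}
Recall that $N^{-1}\Tr G(z)G(w)=(s(z)-s(w))/(z-w)$. The curve $E\mapsto z_k$ has derivative $\theta^{-1}(t+(1-t)/(1-m^2))$, which is bounded and has real part at least $1/2$. Integrating \eqref{ll4} along this curve, we obtain from \eqref{Ycov} and \eqref{small} that
\[
\sum_{k\ge k_0}\E_k\big(Y_k(z_k)Y_k(z_k')\big)=\oo(\log N).
\]

Next, $\overline{Y_k(z_k')}=Y_k(\bar z_k')$ and $N|z_k-\bar z_k'|\ge n_k$. By \eqref{ll3}, $\E|s_k(z_k)-m|\le C(\omega_k^{1/2}+n_k/N)$. So \eqref{Ycov} and \eqref{small} give
\[
\sum_{k\ge k_0}\E_k\big(Y_k(z_k)\overline{Y_k(z_k')}\big)=\frac2{\beta N}\sum_{k=0}^{N-1}\frac{m-\bar m'}{z_N-\bar z_N'+(1-k/N)(m-\bar m')}+\oo(\log N),
\]
where including the terms $k<k_0$ on the right costs $\OO(\log\log N)$. Comparing the sum with an integral, the right side equals
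\[
-\frac2\beta\log\big(|E-E'|+N^{-1}\big)+\oo(\log N).
\]
Multiplication by $m\bar m'=1+\OO(|E-E'|+N^{-1})$ changes the main term by $\OO(1)$. Thus the conditional covariances of the real and imaginary parts converge to those of $(Z_i)$. Moreover $\sum_k\E|Y_k(z_k)|^4\le C\sum_k\omega_k/n_k=\oo(\log N)$, which gives Lyapunov's condition.

Let $\Omega_N$ be events determined by $H_{k_0}$, with probabilities bounded below. Under $\P(\,\cdot\mid\Omega_N)$, the martingale property and the above estimates remain valid. So the martingale central limit theorem \cite[Corollary 3.1]{HalHey} gives convergence to $(Z_i)$ under these measures, also along subsequences. Now fix a bounded continuous test function, and take for $\Omega_N$ the event that its conditional expectation exceeds the limiting value by $\e$. This forces $\P(\Omega_N)\to0$, which is the claim.
\end{proof}

\subsection{Proof of Theorems \ref{main} and \ref{multi}.}
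Let $u_N=\E\min(|\xi|^4,N|\xi|^2)$, so that $u_N\ge v_N$.

\begin{lemma}\label{decomp}
For any sequence $E=E_N\in I$,
\[
L_N(E)=a_N(E)+S_N(E)+X_N(E)+\oo_\P(\sigma_N).
\]
If $\E|\xi|^{11/3}<\infty$, then $a_N(E)=\OO(1)$.
\end{lemma}

\begin{proof}
We have $\log\det(E+\ii/N-W)=N\log\theta+\log\det(z_N-H)$. Put $\alpha=m^2/\theta^2$, $\alpha_0=m_{sc}(E)^2$ and $\e_N=1-\theta+N^{-1}$. Then $\ell(|H_{ij}|^2)=\log(1-\alpha|W_{ij}|^2)$ and $|\alpha-\alpha_0|\le C\e_N$. Since $\alpha_0$ stays away from $[0,\infty)$, the function $d(x)=\log(1-\alpha x)-\log(1-\alpha_0x)$ satisfies, for $x\ge0$,
\begin{equation}\label{dx}
|d(x)|\le C\e_N\min(1,x),\qquad|d(x)+(\alpha-\alpha_0)x|\le C\e_N\min(x,x^2).
\end{equation}
By the first bound, $\sum_{i<j}d(|W_{ij}|^2)$ has variance $\OO(\e_N^2v_N)=\oo(v_N)$. Also $N\delta^{6/5}=\oo(v_N)$. So Proposition \ref{sum} shows that $L_N(E+\ii/N)-S_N(E)-X_N(E)$ is within $\oo(\sigma_N)$ of a constant in $L^1$. We may take this constant to be the mean, which is $a_N(E)$. Proposition \ref{reg} now gives the first statement.

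If $\E|\xi|^{11/3}<\infty$, dominated convergence gives $u_N=\oo(N^{1/6})$, so the explicit value of $c_N(E)$ applies. Let $\Phi(z)=\int\log(z-x)\rho(x)\rd x$. Then $\Phi=\log(-1/m_{sc})+m_{sc}^2/2$ and $\Phi'=-m_{sc}$. Taking expectations in Proposition \ref{sum} and using the second bound in \eqref{dx},
\[
a_N(E)=N\Big(\log\theta+\Phi(z_N)-\Phi(E)+\frac{m^2}2(1-\theta^{-2})\Big)+\OO(1+\e_Nu_N).
\]
The bracket equals $-(1-\theta)(1+Em_{sc}(E)+m_{sc}(E)^2)+\OO(\e_N^2+N^{-1})$, and the first term vanishes. Since $N\e_N\le u_N+1$, we conclude that $a_N(E)=\OO(1+u_N^2/N)=\OO(1)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{multi}]
For $x\ge0$ we have $|\log(1-\alpha_0x)|\le C\log(1+x)$. Separating the cases $x\le N^4$ and $x>N^4$,
\[
\log^2(1+x)\le C\log^2N\,\min(1,x^2)+CN^{-2}x .
\]
So each term of $S_N(E)$ has variance at most $CN^{-2}v_N\log^2N$. At most $N^2/\log^3N$ terms involve entries outside $H_{k_0}$. Hence $S_N(E)=\E_{k_0}S_N(E)+\oo_\P(\sigma_N)$. With Lemma \ref{decomp} and \eqref{early}, this gives
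\begin{equation}\label{final}
\begin{aligned}
L_N(E_i)-a_N(E_i)&=\E_{k_0}S_N(E_i)+X_N'(E_i)+\oo_\P(\sigma_N),\\
S_N(E_i)+\sqrt{\beta^{-1}\log N}\,Z_i&=\E_{k_0}S_N(E_i)+\sqrt{\beta^{-1}\log N}\,Z_i+\oo_\P(\sigma_N).
\end{aligned}
\end{equation}
The first statement follows by conditioning on $H_{k_0}$ and applying Proposition \ref{clt}.

For the second, let $\mu_4(x)=\E(|\xi|^4\one_{|\xi|\le x})$. A dyadic decomposition gives
\[
\mu_4(\sqrt N)\le v_N\le u_N\le\sum_{j\ge0}4^{1-j}\mu_4(2^j\sqrt N).
\]
Therefore, for $a\in\{1/2,1\}$,
\begin{equation}\label{equiv}
\mu_4(x)=\oo(\log^ax)\iff v_N=\oo(\log^aN)\iff u_N=\oo(\log^aN).
\end{equation}
These conditions imply that $\E|\xi|^{11/3}<\infty$. In all cases, $|\E S_N(E)|+\var S_N(E)\le Cu_N$. Under \eqref{sharp} we thus have $\sigma_N^2\sim\log N$ and $a_N(E)+S_N(E)=\oo_\P(\sqrt{\log N})$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
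At $E=0$ we have $m_{sc}^2=-1$. So $\re L_N(0)=\log|\det W|+N/2$, $S_N(0)=S_N$ and $\re a_N(0)=a_N+\OO(1)$. Let $F_1$ and $F_2$ be the two distribution functions in \eqref{maineq}. For the real part, the convergence in Proposition \ref{clt} holds in Kolmogorov distance, because the limit is continuous. By \eqref{final}, for every $\e>0$ and uniformly in $x$,
\[
F_2(x-\e\sigma_N)-\oo(1)\le F_1(x)\le F_2(x+\e\sigma_N)+\oo(1).
\]
Both statements of the theorem now follow from Lemma \ref{decomp} and the estimate
\begin{equation}\label{anti}
\sup_x\P\big(|S_N+\sqrt{\beta^{-1}\log N}\,Z-x|\le L\big)\le CL/\sigma_N\qquad(L\ge1),
\end{equation}
which we prove next. If $v_N\le\log N$, the Gaussian term gives \eqref{anti}. Otherwise we use Esseen's inequality \cite{Ess}. It states that a sum of independent variables $\Xi_l$ lies in a given interval of length $1$ with probability at most $C(\sum_l\E\min(|\Xi_l-\Xi_l'|^2,1))^{-1/2}$, where $\Xi_l'$ is an independent copy of $\Xi_l$. For the terms of $S_N$ we have $\P(0\le\Xi'\le2/N)\ge1/2$. So the sum in this bound is at least $cN^2\,\E\min(\Xi^2,1)-C\ge c'v_N$, and \eqref{anti} follows.
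\end{proof}

\subsection{Proof of Corollary \ref{cor}.}
We start with (iii). By Theorem \ref{main}, we may replace $\log|\det W|$ by $S_N+\sqrt{\beta^{-1}\log N}\,Z$. By \eqref{anti} and \eqref{bN}, we need only consider $b_N'\ge c\sqrt{\log N}$. Split the Gaussian into $N$ independent equal parts. After division by $b_N'$ we have a row sum of an infinitesimal triangular array $(T_l)$.

The normal convergence criterion \cite[\S26]{GneKol} states that such sums converge to $\mathscr N(0,1)$ after some centering if and only if, for every $\e>0$, $\sum_l\P(|T_l|\ge\e)\to0$ and $\sum_l\var(T_l\one_{|T_l|<\e})\to1$. As $0\le\E\,\Xi\le1/N$, these conditions read
\begin{equation}\label{GK}
N^2\,\P(\Xi\ge\e b_N')\to0,\qquad\frac{\beta^{-1}\log N+\binom N2\E(\Xi^2\one_{\Xi<\e b_N'})}{(b_N')^2}\to1 .
\end{equation}
If \eqref{lind} holds, then \eqref{GK} holds with $b_N'=b_N$. Conversely, assume \eqref{GK}, and consider the decreasing function
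\[
g_N(b)=b^{-2}\big(\beta^{-1}\log N+\tbinom N2\E\min(\Xi^2,b^2)\big).
\]
Then $g_N(xb_N')\to x^{-2}$ for every $x>0$. Since $g_N(b_N)=1$, we get $b_N'/b_N\to1$, and \eqref{lind} follows.

For (ii), convergence with $b_N'=\sqrt{\beta^{-1}\log N}$ forces $b_N^2\sim\beta^{-1}\log N$. Then \eqref{bN} gives $v_N=\oo(\log N)$. Conversely, if $u_N=\oo(\log N)$ then $\var S_N=\oo(\log N)$, and Theorem \ref{main} gives the convergence. Now use \eqref{equiv}.

For (i), each of the two statements implies the condition in (ii), so we may assume that condition. Then $a_N=\OO(1)$ and $\var S_N=\oo(\log N)$. So \eqref{classical} is equivalent to $\E S_N=\oo(\sqrt{\log N})$. Finally,
\[
-\E S_N=\tbinom N2\,\E\big(|\xi|^2/N-\log(1+|\xi|^2/N)\big)
\]
lies between $cu_N$ and $Cu_N$, and we conclude by \eqref{equiv}.\qed

\appendix
\setcounter{section}{1}\setcounter{equation}{0}\setcounter{theorem}{0}
\section*{Appendix A:\quad The Local Law with Two Moments}
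\addcontentsline{toc}{section}{Appendix A: The Local Law with Two Moments}

We prove Theorem \ref{local}. As in \cite{CacMalSch} we descend through the scales, and as in \cite{Agg} we must allow a few rows to behave atypically. With two moments, a given row is typical only with probability $1-\oo(1)$. We show that the average over the rows nevertheless satisfies an exponential bound.

A superscript $(j)$ indicates that row and column $j$ of $H_k$ are deleted, with $t$ and $m$ unchanged. We write $\P^{(j)}$ and $\E^{(j)}$ for conditioning on the resulting minor. In this appendix $h$ is the $j$th column of $H_k$ without its diagonal entry, and $\cB$ is the event that $h$ has a large entry. The Schur complement formula gives
\[
\mathsf D_j:=-1/G_{jj}=z-H_{jj}+h^*G^{(j)}h,\qquad G_{ii}-G_{ii}^{(j)}=G_{ij}G_{ji}/G_{jj}.
\]
Together with the Ward identity, this implies
\begin{equation}\label{rank}
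|G_{jj}|+\sum_{i\ne j}|G_{ii}-G_{ii}^{(j)}|\le\frac1\eta,\qquad\text{so that }\ |s-s^{(j)}|\le\frac1n .
\end{equation}
The equation for $m$ gives
\begin{equation}\label{selfc}
(\zeta+s)\Delta=\frac1N\sum_{j\le k}\big(1+(z+s)G_{jj}\big).
\end{equation}
Since $\partial_z\zeta=1/(1-tm^2)$ has positive real part, the condition $\im\zeta\ge\kappa$ persists on the vertical ray above $z$.

\begin{lemma}\label{ball}
For any deterministic positive semidefinite matrix $B\ne0$,
\[
\P(h^*Bh\le c\Tr B/N)\le C\exp(-c\Tr B/\|B\|).
\]
\end{lemma}

\begin{proof}
Let $x=\theta\sqrt Nh$. Choose $K$ such that $\xi$ conditioned on $|\xi|\le K$ is not constant. Obtain $x'$ from $x$ by resampling each coordinate of modulus at most $K$ from this conditional law. Given the positions and values of the other coordinates, $x$ and $x'$ are independent with the same law. By Jensen's inequality,
\[
\P(\|B^{1/2}x\|\le r)^2\le\P(F\le2r),\qquad F=\|B^{1/2}(x-x')\| .
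\]
The coordinates of $x-x'$ are independent, centered and bounded by $2K$, and have a fixed variance $\sigma^2>0$. The variable $F$ is a convex, $\|B\|^{1/2}$-Lipschitz function of them. Talagrand's inequality \cite[Theorem 2.1.13]{Tao} gives $\P(|F-\E F|\ge u)\le Ce^{-cu^2/\|B\|}$. In particular $(\E F)^2\ge\sigma^2\Tr B-C\|B\|$. We may assume that $\Tr B/\|B\|$ is large, and then the choice $r=\sigma\sqrt{\Tr B}/4$ concludes the proof.
\end{proof}

Let $L\ge1$ and $z'=\re z+\ii L\eta$. There is a constant $K$, depending only on $\kappa$ and $\nu$, such that
\begin{equation}\label{tail}
\im\big(z'+s^{(j)}(z')\big)\ge\frac\kappa4\quad\Longrightarrow\quad\P^{(j)}\Big(\im\mathsf D_j(z)\le\frac1{KL}\Big)\le Ce^{-cLn}.
\end{equation}
Indeed, $\im\mathsf D_j(z)\ge\im\mathsf D_j(z')/L$ by \eqref{pick}, and $\im\mathsf D_j(z')=L\eta+h^*Bh$ with $B=\im G^{(j)}(z')$. If $L\eta\ge\kappa/8$ there is nothing to prove. Otherwise $\Tr B\ge\kappa N/8$ and $\|B\|\le1/(L\eta)$, and Lemma \ref{ball} applies.

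\begin{proposition}\label{weak}
Let $\Lambda(z)=N^{-1}\sum_{j\le k}|G_{jj}-m|$. If $\im\zeta\ge\kappa$, then $\P(\Lambda(z)>\kappa/4)\le Ce^{-cn}$.
\end{proposition}

\begin{proof}
Since $\Lambda\le2/\eta$, we may assume $\eta\le8/\kappa$. We will choose a small constant $\e$, and we may also assume that $n$ and $N$ are large in terms of $\e$. Let $\Lambda_*=\sup_{y\ge0}\Lambda(z+\ii y)$. We first prove that
\begin{equation}\label{gap}
\P(\Lambda_*\le\kappa/2,\ \Lambda>\kappa/8)\le Ce^{-cn}.
\end{equation}
Let $\psi$ be a Lipschitz function with values in $[0,1]$, equal to $1$ on $[0,1/2]$ and to $0$ on $[5/8,\infty)$. With $K$ as in \eqref{tail}, set
\[
\Theta=\frac1N\sum_j(|G_{jj}|-K)_+,\qquad f_j=\psi\Big(\frac{\Lambda_*}\kappa\Big)\psi\Big(\frac\Theta\e\Big)\Big|G_{jj}+\frac1{z+s}\Big|,\qquad F=\frac1N\sum_jf_j .
\]
By \eqref{rank}, deleting the index $j$ changes each of $s$, $\Lambda_*$ and $\Theta$ by at most $2/n$. If $F$ or $F^{(j)}$ is nonzero, then $\Lambda$ and $\Lambda^{(j)}$ are bounded, and $\im(z+s)$ and $\im(z+s^{(j)})$ are at least $\kappa/4$. Using \eqref{rank} again, we get
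\begin{equation}\label{lip}
|F-F^{(j)}|\le C_\e/n .
\end{equation}

Next we bound $\E^{(j)}f_j$. The variable $f_j$ vanishes unless $\Theta^{(j)}\le\e$ and $|s^{(j)}-tm|\le3\kappa/4$ on the whole ray above $z$. Fix a minor with these properties. Then \eqref{tail} holds for all $L$, so $\E^{(j)}|G_{jj}|^2\le C$. Moreover,
\[
\mathsf D_j-z-s^{(j)}=-H_{jj}+\sum_{i\ne l}\bar h_iG^{(j)}_{il}h_l+\sum_i\big(|h_i|^2-N^{-1}\big)G^{(j)}_{ii}.
\]
In the last sum, split $G^{(j)}_{ii}$ into a part of modulus at most $K$ and a part of modulus $(|G_{ii}^{(j)}|-K)_+$. By \eqref{entries},
\[
\E^{(j)}|\mathsf D_j-z-s^{(j)}|\le CN^{-1/2}+Cn^{-1/2}+K\big(2\sqrt\delta+\theta^{-2}-1\big)+3\Theta^{(j)}\le4\e .
\]
We also have $f_j\le C(1+|G_{jj}|)\min(1,|\mathsf D_j-z-s^{(j)}|)+C/n$. By Cauchy--Schwarz, $\E^{(j)}f_j\le C\sqrt\e$, with $C$ independent of $\e$.

We now bound the Laplace transform of $F$, in the spirit of Stein's method for concentration \cite{Cha}. For $0\le u\le n/C_\e$, two applications of \eqref{lip} give
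\[
\E(Fe^{uF})\le\frac eN\sum_j\E\big(f_je^{uF^{(j)}}\big)\le\frac{C\sqrt\e}N\sum_j\E e^{uF^{(j)}}\le C_1\sqrt\e\,\E e^{uF},
\]
with $C_1$ independent of $\e$. Integrating, $\log\E e^{uF}\le C_1\sqrt\e\,u$. Therefore $\P(F>2C_1\sqrt\e)\le e^{-c_\e n}$. In addition, \eqref{tail} gives $\E(\Theta\one_{\Lambda_*\le\kappa/2})\le Ce^{-cn}$.

So on the event $\{\Lambda_*\le\kappa/2\}$, outside a set of probability at most $C_\e e^{-c_\e n}$, both cutoffs equal $1$ and $F\le2C_1\sqrt\e$. In that case \eqref{selfc} gives $|\Delta|\le F|z+s|/|\zeta+s|\le(1+1/\kappa)F$. Hence
\[
\Lambda\le F+\frac{|\Delta|}{|\zeta||z+s|}\le CF\le\frac\kappa8
\]
if $\e$ is small enough. This proves \eqref{gap}.

By \eqref{pick}, $|\eta\,\partial_\eta\Lambda|\le\Lambda+2$ almost everywhere. Suppose that $\Lambda(z)>\kappa/4$, and let $\eta'$ be the largest height on the ray at which $\Lambda=\kappa/4$. Put $\eta_l=e^{l\kappa/24}\eta$, and choose $l\ge0$ with $\eta_l\le\eta'<\eta_{l+1}$. Then $|\Lambda-\kappa/4|<\kappa/8$ on $[\eta_l,\eta']$, so the event in \eqref{gap} occurs at height $\eta_l$. The probability of this is at most $\sum_lCe^{-cN\eta_l}\le Ce^{-cn}$.
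\end{proof}

\begin{proof}[Proof of Theorem \ref{local}]
Proposition \ref{weak} contains \eqref{ll1}. Applied at $\re z+\ii L\eta$ and combined with \eqref{tail} for the matrix $H_{k+1}$, it gives the bound on $\im D$ in \eqref{ll2}. The same bound for the sizes $k-1$ and $k-2$ controls $G_{jj}$ and $G_{ii}^{(j)}$. For $i\ne j$, we have $G_{ij}G_{ji}=G_{jj}(G_{ii}-G_{ii}^{(j)})$. Positivity of $\im G$ gives $|G_{ij}-\overline{G_{ji}}|\le2|G_{ii}G_{jj}|^{1/2}$. Together these imply
\[
|G_{ij}|\le4\max\big(|G_{ii}|,|G_{jj}|,|G_{ii}^{(j)}|\big),
\]
which completes the proof of \eqref{ll2}.

For \eqref{ll3}, fix $j$ and let
\[
P=1+(z+s^{(j)})G_{jj},\qquad Q=-H_{jj}+\sum_{i\ne l}\bar h_iG^{(j)}_{il}h_l+\sum_i\big(|\tilde h_i|^2-N^{-1}\big)G^{(j)}_{ii}.
\]
Then $\E^{(j)}Q=0$ and $\E^{(j)}|Q|^2\le M\omega$, with $M$ a function of the minor. The variable $P$ is tame, and $P=-QG_{jj}$ outside $\cB$. So $|P|\le M(\min(1,|Q|)+\one_\cB)$, and $\E|P|^2=\OO(\omega^{1-})$ by \eqref{holder}. By \eqref{selfc} and \eqref{rank}, $\E|\Delta|^2=\OO(\omega^{1-})$. The identity $\zeta(G_{jj}-m)=P-(s^{(j)}-tm)G_{jj}$ then gives the first part of \eqref{ll3}.

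To improve the bound on $\Delta$, write
\[
P=-mQ-(G_{jj}-m)Q+\one_\cB(P+QG_{jj}).
\]
The first term is conditionally centered. By the conditional Cauchy--Schwarz inequality,
\[
\E|\E^{(j)}P|^2\le2\omega\,\E\Big(M\big(|G_{jj}-m|+\one_\cB|G_{jj}|\big)^2\Big)+2\delta\,\E|P|^2=\OO(\omega^{2-}).
\]
The function $\varphi(w)=\overline{(w-tm)}/(\zeta+w)$ is Lipschitz on the closed upper half-plane, and $|\varphi(w)|\le C|w-tm|$. By \eqref{selfc}, symmetry and \eqref{rank},
\[
\E|\Delta|^2=t\,\E\big((1+(z+s)G_{jj})\varphi(s)\big)=t\,\E\big(\varphi(s^{(j)})\,\E^{(j)}P\big)+\OO\Big(\frac{\E|P|+\E|G_{jj}\Delta|}n\Big)=\OO(\omega^{3/2-}).
\]

Finally, $\partial_zs=\partial_z\zeta-1+\partial_z\Delta$. Cauchy's formula on the circle of radius $\eta/2$ around $z$ gives $\E|\partial_z\Delta|\le C\omega^{1/2}/\eta$. This proves \eqref{ll4}.
\end{proof}

\setcounter{section}{2}\setcounter{equation}{0}\setcounter{theorem}{0}
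\section*{Appendix B:\quad Fluctuations of Individual Eigenvalues}
\addcontentsline{toc}{section}{Appendix B: Fluctuations of Individual Eigenvalues}

We deduce Theorem \ref{indiv} from Theorem \ref{multi} by inverting the counting function, as in \cite{Gus,BouMod}. If $E$ is not an eigenvalue, then $\im L_N(E)=\pi\,\#\{j:\lambda_j>E\}-\pi N\int_E^2\rho$. Hence
\[
\lambda_k\le E\iff\im L_N(E)\le\pi N\int_{\gamma_k}^E\rho(x)\,\rd x .
\]
Fix $x_1,\dots,x_p\in\mathbb R$, and take
\[
E_i=\gamma_{k_i}+\frac{x_i\sqrt{\beta^{-1}\log N}}{\pi N\rho(\gamma_{k_i})},\qquad\text{so that}\quad\pi N\int_{\gamma_{k_i}}^{E_i}\rho(x)\,\rd x=x_i\sqrt{\beta^{-1}\log N}+\oo(1).
\]
The quantities $|E_i-E_j|+N^{-1}$ and $(1+|k_i-k_j|)/N$ agree up to a factor $\OO(\sqrt{\log N})$. So Theorem \ref{multi} applies with the same $c_{ij}$, and
\[
\P(\lambda_{k_i}\le E_i\text{ for all }i)\to\P(\im Z_i\le x_i\text{ for all }i).
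\]
This proves Theorem \ref{indiv}.\qed

\begin{thebibliography}{99}
\small
\bibitem{Agg} A. Aggarwal, Bulk universality for generalized Wigner matrices with few moments, \emph{Probab. Theory Related Fields} 173 (2019).
\bibitem{BaiYao} Z. D. Bai and J. Yao, On the convergence of the spectral empirical process of Wigner matrices, \emph{Bernoulli} 11 (2005).
\bibitem{BCEHK} Z. Bao, G. Cipolloni, L. Erd\H{o}s, J. Henheik and O. Kolupaiev, Decorrelation transition in the Wigner minor process, arXiv:2503.06549.
\bibitem{BaoPanZho} Z. Bao, G. Pan and W. Zhou, The logarithmic law of random determinant, \emph{Bernoulli} 21 (2015).
\bibitem{BenMal} F. Benaych-Georges and A. Maltsev, Fluctuations of linear statistics of half-heavy-tailed random matrices, \emph{Stochastic Process. Appl.} 126 (2016).
\bibitem{Bou} P. Bourgade, Extreme gaps between eigenvalues of Wigner matrices, \emph{J. Eur. Math. Soc.} 24 (2022).
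\bibitem{BouLopZei} P. Bourgade, P. Lopatto and O. Zeitouni, Optimal rigidity and maximum of the characteristic polynomial of Wigner matrices, arXiv:2312.13335.
\bibitem{BouMod} P. Bourgade and K. Mody, Gaussian fluctuations of the determinant of Wigner matrices, \emph{Electron. J. Probab.} 24 (2019).
\bibitem{BouModPai} P. Bourgade, K. Mody and M. Pain, Optimal local law and central limit theorem for $\beta$-ensembles, \emph{Comm. Math. Phys.} 390 (2022).
\bibitem{CacMalSch} C. Cacciapuoti, A. Maltsev and B. Schlein, Bounds for the Stieltjes transform and the density of states of Wigner matrices, \emph{Probab. Theory Related Fields} 163 (2015).
\bibitem{CarWri} A. Carbery and J. Wright, Distributional and $L^q$ norm inequalities for polynomials over convex bodies in $\mathbb R^n$, \emph{Math. Res. Lett.} 8 (2001).
\bibitem{Cha} S. Chatterjee, Stein's method for concentration inequalities, \emph{Probab. Theory Related Fields} 138 (2007).
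\bibitem{PenGin} V. de la Pe\~na and E. Gin\'e, \emph{Decoupling: From Dependence to Independence}, Springer, 1999.
\bibitem{DelLeC} R. Delannay and G. Le Ca\"er, Distribution of the determinant of a random real-symmetric matrix from the Gaussian orthogonal ensemble, \emph{Phys. Rev. E} 62 (2000).
\bibitem{Ess} C.-G. Esseen, On the concentration function of a sum of independent random variables, \emph{Z. Wahrsch. Verw. Gebiete} 9 (1968).
\bibitem{GneKol} B. V. Gnedenko and A. N. Kolmogorov, \emph{Limit Distributions for Sums of Independent Random Variables}, Addison-Wesley, 1954.
\bibitem{Gus} J. Gustavsson, Gaussian fluctuations of eigenvalues in the GUE, \emph{Ann. Inst. H. Poincar\'e Probab. Statist.} 41 (2005).
\bibitem{HalHey} P. Hall and C. C. Heyde, \emph{Martingale Limit Theory and Its Application}, Academic Press, 1980.
\bibitem{He} Y. He, Bulk eigenvalue fluctuations of sparse random matrices, arXiv:1904.07140.
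\bibitem{JKOP} I. M. Johnstone, Y. Klochkov, A. Onatski and D. Pavlyshyn, An edge CLT for the log determinant of Wigner ensembles, arXiv:2011.13723.
\bibitem{LanSos} B. Landon and P. Sosoe, Applications of mesoscopic CLTs in random matrix theory, \emph{Ann. Appl. Probab.} 30 (2020).
\bibitem{LSSX} S.-H. Liu, Q.-M. Shao, H. Shi and J.-Y. Xu, Universality transitions in the logarithmic law of random determinants beyond the fourth moment, arXiv:2609.11688.
\bibitem{Mod} K. Mody, The log-characteristic polynomial of generalized Wigner matrices is log-correlated, arXiv:2302.05956.
\bibitem{MOO} E. Mossel, R. O'Donnell and K. Oleszkiewicz, Noise stability of functions with low influences: invariance and optimality, \emph{Ann. of Math.} 171 (2010).
\bibitem{NguVu} H. H. Nguyen and V. Vu, Random matrices: law of the determinant, \emph{Ann. Probab.} 42 (2014).
\bibitem{ORo} S. O'Rourke, Gaussian fluctuations of eigenvalues in Wigner random matrices, \emph{J. Stat. Phys.} 138 (2010).
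\bibitem{SooWar} P. von Soosten and S. Warzel, Random characteristics for Wigner matrices, \emph{Electron. Commun. Probab.} 24 (2019).
\bibitem{Tao} T. Tao, \emph{Topics in Random Matrix Theory}, American Mathematical Society, 2012.
\bibitem{TaoVu} T. Tao and V. Vu, A central limit theorem for the determinant of a Wigner matrix, \emph{Adv. Math.} 231 (2012).
\end{thebibliography}

\end{document}
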